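\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nit}{\noindent}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Chaotic orbits of ABC flows with stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nit We show that the Arnold-Beltrami-Childress (ABC) flow has positive topological entropy for every triple $(A,B,C)$ that is close to $(1,1,1)$ but not proportional to it. For these flows, each walk on a fixed sublattice of $(2\pi\Z)^3$ is followed by an orbit, and there are periodic orbits on the torus with rotation vectors in all rational directions. We also show that the entropy is positive for every ABC flow with a stagnation point and one small nonzero parameter. The case $A=B=C$ remains open, but it is the only possible exception in a neighborhood of itself.
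\end{abstract}

\section{Introduction}
The ABC flows are the steady Euler flows on $(\R/2\pi\Z)^3$ whose particle paths $X=(x,y,z)$ solve
\begin{equation}\label{abc}
\dot x=A\sin z+C\cos y,\qquad \dot y=B\sin x+A\cos z,\qquad \dot z=C\sin y+B\cos x.
\end{equation}
Translations change the signs of the parameters, so we take $A,B,C\ge0$. The system is integrable if $ABC=0$. Following Arnold \cite{Ar} and the computations in \cite{He,D}, one expects chaos in all other cases.

Stagnation points exist exactly when $A^2,B^2,C^2$ obey the triangle inequalities \cite{D}. Up to scaling, these parameters fill a triangle. Its vertices are integrable cellular flows such as $(0,1,1)$, and its center is the much studied 1-1-1 flow.

The proofs of chaos in \cite{ZKLH,HZD} use Melnikov's method, with two unequal parameters fixed and the third one small. They therefore apply only outside the triangle. The results of \cite{Zi1,Zi2,MP,SL} exclude first integrals but do not produce chaotic orbits. Xin, Yu and Zlato\v s \cite{XYZ} found periodic orbits in the three coordinate directions for the 1-1-1 flow and its neighbors, and they pointed out the lack of a rigorous construction of chaotic orbits for that flow. They also drew attention to the chaotic layer seen for $B=C=1$ and small $A$, which is studied in \cite{MXYZ}.

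We know of no proof of chaos for any ABC flow with a stagnation point. In this regime one has to work with heteroclinic cycles between stagnation points, which have real eigenvalues. Neither the Smale-Birkhoff theorem nor Shilnikov's theorem applies to such cycles. Our main result gives chaos in a punctured neighborhood of the center of the triangle, far from all integrable flows.

\begin{theo}\label{main}
There are $\eps_0,M>0$ and $N\in\mathbb N$ with the following property. Let $A+B+C=3$, and assume that $\eps=|(A,B,C)-(1,1,1)|$ satisfies $0<\eps<\eps_0$.

(i) The topological entropy of \eqref{abc} on the torus is at least $1/(M|\log\eps|)$.

(ii) For each sequence $(k_n)_{n\in\Z}$ in $\Z^3$ with $|k_{n+1}-k_n|\le1$, there are a solution $X$ and times $t_n$ such that $M^{-1}|\log\eps|\le t_{n+1}-t_n\le M|\log\eps|$ and
$$
|X(t)-2\pi Nk_n|\le M\qquad\text{for } t\in[t_n,t_{n+1}].
$$

(iii) For each $k\in\Z^3$ there are $T>0$ and a nonconstant solution with
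$$
X(t+T)=X(t)+2\pi Nk\qquad\text{for all } t\in\R.
$$
\end{theo}

Our second result treats the vertices. It includes the flows with $B=C=1$ and small $A>0$.

\begin{theo}\label{layer}
There is $\eps_1>0$ such that each ABC flow with a stagnation point and $0<\min\{A,B,C\}\le\eps_1\max\{A,B,C\}$ has positive topological entropy.
\end{theo}

{\it Remarks.} 1. The condition $A+B+C=3$ only fixes the unit of time.\smallskip

2. We do not prove that the 1-1-1 flow itself is chaotic. Our orbits stay near a network of straight heteroclinic orbits of that flow, and they degenerate as $\eps\to0$. When $\eps=0$, an orbit passing close to a diagonal connection is turned about it by nearly $\sqrt3\pi/2$, while a multiple of $\pi/3$ is needed to stay near the network. Splitting the connection supplies the missing turn.\smallskip

3. The straight connections are known (see \cite{D,CS,Zi1}). The cycles they form are of the type studied by Bykov \cite{By} and by Glendinning and Sparrow \cite{GS}; see \cite{BR} for conservative cycles between saddle-foci. Our shadowing argument is a form of the method of covering relations \cite{ZG}. The proof of Theorem \ref{layer} uses the idea of multi-pulse orbits from \cite{HW,CKT}.

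\medskip

\nit{\bf Applications to transport.} Taking $k_n=\frac12n^\lambda e+O(1)$ for $n\ge0$ in Theorem \ref{main}(ii) gives the following.

\begin{cor}
For the flows in Theorem \ref{main}, each unit vector $e$ and each $\lambda\in(0,1]$, there is a solution such that $X(t)/|X(t)|\to e$ and $|X(t)|$ is comparable to $t^\lambda$ as $t\to\infty$.
\end{cor}

By \cite{XY}, the flame speed of the G-equation in a direction $e$ grows linearly with the flow amplitude exactly when some orbit has $\limsup_{t\to\infty}e\cdot X(t)/t>0$. In \cite{XYZ} this was deduced from periodic orbits along the axes. The corollary shows that the chaotic set alone also produces linear growth in all directions. Moreover, positive entropy is necessary for a smooth flow to be a fast dynamo \cite{KY}, and both theorems verify this condition.

\section{Proof of Theorem \ref{main}}
Let $\Pi=(1,1,1)^\perp$, and let $u_\mu$ be the ABC field with parameters $(1,1,1)+\mu$, where $\mu\in\Pi$ and $\eps=|\mu|$. In Step 1 we describe the heteroclinic network of $u_0$. In Step 2 we compute how it splits for $\mu\ne0$, and in Step 3 we show that suitable paths in the network are then followed by orbits. Step 4 uses symmetries to produce enough such paths.

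\medskip

\nit{\bf Step 1:} Call an isometry $S$ of $\R^3$ a {\it symmetry} if $SX(t)$ is a solution whenever $X(t)$ is, and a {\it reversal} if $SX(-t)$ is. For all ABC flows, the translation $\tau$ by $(\pi,\pi,\pi)$ is a reversal, and so are the half-turns about the lines in
\begin{equation}\label{axes}
\R\times(\tfrac\pi2+\pi\Z)\times\pi\Z,\qquad \pi\Z\times\R\times(\tfrac\pi2+\pi\Z),\qquad(\tfrac\pi2+\pi\Z)\times\pi\Z\times\R.
\end{equation}
Let $\G$ be the group generated by these maps. It permutes the lines \eqref{axes}, and the distance between two nonparallel ones lies in $\frac\pi2+\pi\Z$.

The field $u_0$ has the additional symmetry $P(x,y,z)=(z,x,y)$. We identify $\Pi$ with $\mathbb C$ so that $(-1,1,0)/\sqrt2=1$ and $P$ is multiplication by $\omega=e^{2\pi i/3}$.

The segment $\ell_0$ of points $(s,s,s)$ with $s=\frac\pi4+\sigma$ and $|\sigma|<\frac\pi2$ is an orbit of $u_0$, on which $\dot\sigma=\sqrt2\cos\sigma$. It runs from $\alpha=-\frac\pi4(1,1,1)$ to $\beta=\tau\alpha$. Along it we have $Du_0=(\cos s)P-(\sin s)P^{-1}$. Hence the variational equation preserves $\Pi$, where it reads
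\begin{equation}\label{nve}
\frac{dw}{d\sigma}=\frac12(\tan\sigma+i\sqrt3)\,w,\qquad\text{so that}\qquad w(\sigma)=\frac{e^{i\sqrt3\sigma/2}}{\sqrt{\cos\sigma}}\,w(0).
\end{equation}
Thus normal directions turn along $\ell_0$ by the angle
$$
\varphi=\frac{\sqrt3\,\pi}2\in\Big(\frac{2\pi}3,\pi\Big).
$$
Put $\nu=1/\sqrt2$. Then $Du_0(\alpha)$ has the eigenvalue $2\nu$ along $\ell_0$ and equals $-\nu I$ on $\Pi$, while $Du_0(\beta)=-Du_0(\alpha)$. The images of $\alpha$ under the symmetries in $\G$ will be called {\it $\alpha$-points}, and those under the reversals {\it $\beta$-points}. The images of $\ell_0$ under $\G$ are the {\it diagonals}. Each of them runs from an $\alpha$-point to a $\beta$-point.

To find orbits in the opposite direction, let
$$
p=\tfrac12(x+y)+\tfrac\pi4,\qquad q=\tfrac12(x-y)+\tfrac\pi4,\qquad c=z+\tfrac\pi4 .
$$
When $(A,B,C)=(\sqrt2a,1+b,1-b)$, the system becomes
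\begin{equation}\label{pqc}
\begin{aligned}
\dot p&=a\sin c+\sin p\sin q-b\cos p\cos q,\\
\dot q&=-a\cos c+\cos p\cos q-b\sin p\sin q,\\
\dot c&=2\sin p\cos q+2b\cos p\sin q.
\end{aligned}
\end{equation}
For $u_0$ we have $a=\nu$ and $b=0$. The line $p=c=0$ is then invariant, with $\dot q=\cos q-\nu$, and $\alpha$ lies on it at $q=\frac\pi4$. Its segments $q\in(-\frac\pi4,\frac\pi4)$ and $q\in(\frac\pi4,\frac{7\pi}4)$ are orbits that end at $\alpha$. Their midpoints lie on vertical lines from \eqref{axes}.

Applying $P$, we obtain six straight orbits arriving at $\alpha$ from the directions $e^{i\pi j/3}$. Their images under $\G$ are the {\it edges}. In particular, six edges leave $\beta$ in the same six directions. Each edge $h$ is mapped to itself by a half-turn $R_h\in\G$ that swaps its ends, so it runs from a $\beta$-point to an $\alpha$-point. For edges at $\alpha$ or $\beta$ with directions $\pm1$, $\pm\omega$, $\pm\omega^2$, the axis of $R_h$ is parallel to the $z$-, $x$-, $y$-axis, respectively.

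\begin{lem}\label{trans}
Along each edge, the unstable manifold of its initial point is transversal to the stable manifold of its endpoint.
\end{lem}

{\it Proof.} By symmetry it suffices to consider the two edges above. If transversality fails, then the normal variational equation
$$
\dot p=\nu c+p\sin q,\qquad\dot c=2p\cos q
$$
has a nonzero solution tending to $0$ as $t\to\pm\infty$. Let $v=1-\sqrt2\cos q$ and $D=vp$, and let primes denote derivatives in $q$. Since $\dot q=-\nu v$, we get $D'=-c$ and $D''=VD$, with $V=2(1-v)/v^2$. Integration by parts over the edge yields
\begin{equation}\label{quad}
\int (D'^2+VD^2)\,dq=0.
\end{equation}
On the first edge $v<0$, so $V>0$ and $D\equiv0$.

On the second edge $0<v\le1+\sqrt2$. Let $Q=1+v-v^2/5>0$ and $Y=2v'/(vQ)$. Using $v''=1-v$ and $v'^2=1+2v-v^2$, we compute
$$
V-Y'-Y^2=\frac{2\,(75-75v+21v^2-v^3)}{25\,Q^2}.
$$
With $r=v-2<1$, the cubic equals $1-3r+15r^2-r^3\ge1-3r+14r^2>0$. We also have
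$$
D'^2+VD^2=(D'-YD)^2+(YD^2)'+(V-Y'-Y^2)D^2,
$$
and $YD^2=O(vp^2)$ vanishes at both ends. So \eqref{quad} again gives $D\equiv0$. In both cases $p\equiv c\equiv0$, a contradiction. \qed

\nit{\bf Step 2:} For small $\mu$, the $\alpha$-points and $\beta$-points persist. Consider the plane that bisects a diagonal $\ell$ perpendicularly. It is met by two one-dimensional manifolds close to $\ell$: the unstable manifold of the perturbed initial point and the stable manifold of the perturbed endpoint. Write the first intersection point minus the second as $d_\ell(\mu)+O(\eps^2)$, with $d_\ell$ linear.

\begin{lem}\label{split}
We have $d_{\ell_0}(\mu)=-Je^{i\pi/3}\mu$, where
$$
J=\int_{-\pi/2}^{\pi/2}\sqrt{\cos\sigma}\,\cos\frac{\sqrt3\sigma}2\,d\sigma>0 .
$$
\end{lem}

{\it Proof.} On $\ell_0$ we have
$$
u_\mu-u_0=(\sin s+\omega\cos s)\mu=\nu e^{i\pi/3}(\cos\sigma-i\sqrt3\sin\sigma)\mu .
$$
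Hence the first-order normal displacements $w^u,w^s$ of the two manifolds solve \eqref{nve} with the extra term $\frac12e^{i\pi/3}(1-i\sqrt3\tan\sigma)\mu$. They are bounded as $\sigma\to-\frac\pi2$ and $\sigma\to\frac\pi2$, respectively. Variation of constants gives
$$
w^u(0)-w^s(0)=\frac{e^{i\pi/3}\mu}2\int_{-\pi/2}^{\pi/2}\sqrt{\cos\sigma}\,e^{-i\sqrt3\sigma/2}(1-i\sqrt3\tan\sigma)\,d\sigma .
$$
The imaginary part of the integrand is odd. An integration by parts shows that the integral equals
$$
J-\sqrt3\int_{-\pi/2}^{\pi/2}\frac{\sin\sigma}{\sqrt{\cos\sigma}}\,\sin\frac{\sqrt3\sigma}2\,d\sigma=J-3J.
$$
Finally, $J>0$ because $|\sqrt3\sigma/2|<\frac\pi2$. \qed

Let $(h,\ell,h')$ be a path consisting of an edge, a diagonal and an edge. Take the direction of $h$ as seen from the initial point of $\ell$, and carry it to the midpoint of $\ell$ by the normal variational equation. This gives a unit vector $e^+$. The direction of $h'$, carried backward from the endpoint of $\ell$, gives a unit vector $e^-$. For $\ell=\ell_0$ and edges with directions $e^{i\theta}$ and $e^{i\theta'}$, we have
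$$
e^+=e^{i(\theta+\varphi/2)},\qquad e^-=e^{i(\theta'-\varphi/2)}.
$$
We call the triple {\it admissible} for $\mu$ if $e^+,e^-$ are linearly independent and
\begin{equation}\label{adm}
d_\ell(\mu)+se^+=s'e^-\qquad\text{for some } s,s'>0.
\end{equation}
A symmetry in $\G$ preserves this property. A reversal $S\in\G$ swaps the roles of $e^\pm$ and changes the sign of $d_\ell$. It therefore takes an admissible triple $(h,\ell,h')$ to the admissible triple $(Sh',S\ell,Sh)$.

\begin{lem}\label{choice}
The unit circle in $\Pi$ is covered by six closed arcs with the following property. For each arc there are edges $h_0,h_1,h_2$ such that $(h_0,\ell_0,h_1)$ and $(h_0,\ell_0,h_2)$ are admissible whenever $\mu/\eps$ lies in the arc. The axes of $R_{h_0},R_{h_1},R_{h_2}$ are mutually perpendicular.
\end{lem}

{\it Proof.} Let $h_0$ arrive at $\alpha$ from the direction $e^{i\theta}$, with $\theta\in\frac\pi3\Z$. Let $h_j$ leave $\beta$ in the direction $e^{i(\theta+j\pi/3)}$, for $j=1,2$. The three axes are then mutually perpendicular. For the triple ending with $h_j$ we have $\arg(e^-/e^+)=j\frac\pi3-\varphi\in(-\pi,0)$. Suppose that
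$$
-\pi<\arg\big(d_{\ell_0}(\mu)/e^+\big)<\tfrac\pi3-\varphi .
$$
As $s$ goes from $0$ to $\infty$, the argument of $(d_{\ell_0}(\mu)+se^+)/e^+$ increases from this value to $0$. So it passes through both $\frac\pi3-\varphi$ and $\frac{2\pi}3-\varphi$, and both triples are admissible. By Lemma \ref{split}, the displayed condition defines an open arc of directions $\mu/\eps$ of length $\frac{4\pi}3-\varphi>\frac\pi3$. Take a closed subarc of length $\frac\pi3$ and use the six values of $\theta$. \qed

\nit{\bf Step 3:} From now on $\mu/\eps$ lies in one of these arcs. Let $\mathcal T$ be the set of all images under $\G$ of the two triples from Lemma \ref{choice}, with the order reversed for reversals. Up to symmetries in $\G$, it has at most four elements. Below $\delta>0$ is small and fixed, and $\eps$ is small depending on $\delta$. Constants in $O(\cdot)$ do not depend on $\delta$ unless indicated.

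\begin{lem}\label{shadow}
Let $(h^n,\ell^n,h^{n+1})\in\mathcal T$ for all $n\in\Z$. Assume that for some $n_0\ge1$ and some symmetry $S\in\G$ we have $h^{n+n_0}=Sh^n$ and $\ell^{n+n_0}=S\ell^n$ for all $n$. Then $u_\mu$ has a solution with $X(t+T)=SX(t)$ for some $T>0$, which follows the path $\dots,h^n,\ell^n,h^{n+1},\dots$ within distance $O(\delta)$. The time it needs for each triple is comparable to $|\log\eps|$. The constants and the bound on $\eps$ do not depend on the path.
\end{lem}

{\it Proof.} By admissibility and compactness, we can fix $0<s_-<s_+$ and $\theta_0>0$ with the following property. For each triple in $\mathcal T$ and $s\in[s_-,s_+]$, the vector $d_\ell(\mu/\eps)+se^+$ is bounded away from $0$. Its angle from $e^-$ is a monotone function of $s$ with values in $(-\pi,\pi)$. The values at $s_-$ and $s_+$ have opposite signs and modulus at least $\theta_0$.

\smallskip

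{\it Local coordinates.} Near $\alpha$ choose coordinates $(w,\zeta)\in\Pi\times\R$, smooth in $\mu$, in which the local stable and unstable manifolds of the perturbed zero are $\{\zeta=0\}$ and $\{w=0\}$. For $\mu=0$ we take $w$ to be the projection of $X-\alpha$ to $\Pi$, and $\zeta=(X-\alpha)\cdot(1,1,1)/\sqrt3+O(|w|^2)$. Only the identity in $\G$ fixes $\alpha$, so $\G$ carries these coordinates to all $\alpha$-points and $\beta$-points. The set $\{|w|,|\zeta|\le\delta\}$ is the {\it box} at such a point. In the box at an $\alpha$-point,
$$
\dot w=\big(-\nu I+O(|w|+|\zeta|+\eps)\big)w,\qquad\dot\zeta=\big(2\nu+O(|w|+|\zeta|+\eps)\big)\zeta .
$$
So $|w|$ decays and $|\zeta|$ grows exponentially. If a solution stays in the box during $[0,t]$ and $\eps t\le\delta$, then the integral of $|w|+|\zeta|+\eps$ over this interval is $O(\delta)$. Therefore
\begin{equation}\label{local}
w(t)=e^{-\nu t}(I+O(\delta))w(0),\qquad\zeta(t)=e^{2\nu t}(1+O(\delta))\zeta(0).
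\end{equation}
At $\beta$-points the same holds with time reversed.

\smallskip

{\it Passage along a diagonal.} Fix $(h,\ell,h')\in\mathcal T$. Let $L_1$ be the solution operator of the normal variational equation from the point where $\ell$ leaves its first box to its midpoint. Let $L_2$ be the one from the midpoint to the point where $\ell$ enters its second box. By \eqref{nve}, these are similarities with ratios $m$ and $1/m$, for some $m=m(\delta)$. Up to angles $O(\delta)$, $L_1$ takes the direction of $h$ to $e^+$, and $L_2$ takes $e^-$ to the direction of $h'$.

For $(\theta,s)\in[-\delta,\delta]\times[s_-,s_+]$, start a solution in the first box at the point where $|w|=\delta$, the angle from $h$ to $w$ is $\theta$, and
\begin{equation}\label{zeta}
\zeta=\zeta(s)=\pm\frac{\eps^2s^2}{m^2\delta}.
\end{equation}
The sign is that of $\zeta$ on $\ell$. The solution leaves the box through $|\zeta|=\delta$ after a time comparable to $|\log\eps|$. By \eqref{local}, its coordinate $w_1$ at that moment satisfies
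$$
L_1w_1=\eps\big(se^++O(\delta)\big).
$$
The flow along $\ell$ between the boxes is smooth in the initial point and in $\mu$. In the two boxes, $w=0$ corresponds to the two manifolds that define $d_\ell$. So the solution enters the second box with
$$
w_2=L_2\big(d_\ell(\mu)+L_1w_1\big)+O_\delta(\eps^2)=\eps L_2\big(d_\ell(\mu/\eps)+se^++O(\delta)\big).
$$
In particular, $|w_2|$ is comparable to $\eps$. The solution then leaves this box through $|w|=\delta$, again after a time comparable to $|\log\eps|$. Let $\zeta'$ be its last coordinate at that moment, and let $\psi$ be the angle from $h'$ to $w$. Both are continuous in $(\theta,s)$, and $\zeta'\to0$ uniformly as $\eps\to0$. By \eqref{local}, $\psi$ differs by $O(\delta)$ from the angle between $e^-$ and $d_\ell(\mu/\eps)+se^+$. So for small $\delta$,
\begin{equation}\label{sweep}
\pm\psi(\theta,s_-)<-\delta\quad\text{and}\quad\pm\psi(\theta,s_+)>\delta\qquad\text{for all }\theta\in[-\delta,\delta],
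\end{equation}
with one choice of the sign.

\smallskip

{\it Passage along an edge.} For small $\psi$, $\zeta'$ and $\mu$, the flow along $h'$ carries the exit point $(\psi,\zeta')$ to the surface $|w|=\delta$ of the next box. Denote the arrival point by $(\Theta,Z)$, where $\Theta$ is the angle from $h'$ and $Z$ is the $\zeta$-coordinate. At $\psi=\zeta'=0$ and $\mu=0$ we have $\Theta=Z=0$, and $\partial_\psi Z\ne0$ by Lemma \ref{trans}. Hence we can fix $\gamma\in(0,\delta)$ and $c_0>0$ so that the following holds for all small $\zeta'$ and $\eps$:
\begin{itemize}
\item If $|\psi|\le\gamma$, then the solution stays within $O(\delta)$ of $h'$, and $|\Theta|<\delta$.
\item The values of $Z$ at $\psi=\gamma$ and $\psi=-\gamma$ have opposite signs and modulus at least $c_0$.
\end{itemize}

{\it Matching.} For the $n$th triple, compute $(\psi,\zeta')$ from $(\theta_n,s_n)$, replace $\psi$ by the nearest point of $[-\gamma,\gamma]$, and apply the passage along $h^{n+1}$. This defines continuous functions $\Theta_n,Z_n$ of $(\theta_n,s_n)$. Using $S$ to identify the indices modulo $n_0$, consider the $2n_0$ equations
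$$
\theta_{n+1}-\Theta_n(\theta_n,s_n)=0,\qquad Z_n(\theta_n,s_n)-\zeta_{n+1}(s_{n+1})=0,
$$
where $\zeta_{n+1}$ is \eqref{zeta} for the next triple. The first left-hand side has opposite signs on the faces $\theta_{n+1}=\pm\delta$. The second has opposite signs on the faces $s_n=s_\pm$, by \eqref{sweep} and because $|\zeta_{n+1}|<c_0$.

The Poincar\'e-Miranda theorem says that a continuous map from a rectangle in $\R^k$ to $\R^k$ has a zero if each component has opposite signs on its own pair of opposite faces. So our system has a solution. At this solution $|Z_n|<c_0$, so no angle $\psi$ was altered. The pieces therefore join to form the desired orbit. \qed

\nit{\bf Step 4:} Write $R_j=R_{h_j}$ for the edges from Lemma \ref{choice}, and define the symmetries
$$
U_1=R_1R_0,\qquad U_2=R_2R_0 .
$$
For $j=1,2$, the triple $(h_0,\ell_0,h_j)$ is in $\mathcal T$, and so is its image under $R_j$. Since $R_jh_j=h_j$ and $R_0h_0=h_0$, this image is $(h_j,R_j\ell_0,U_jh_0)$. The two triples together form a path from $h_0$ to $U_jh_0$. Applying symmetries, we see that each word $S=U_{j_1}\cdots U_{j_n}$ defines a path through the edges
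$$
h_0,\quad U_{j_1}h_0,\quad U_{j_1}U_{j_2}h_0,\quad\dots,\quad Sh_0 .
$$
Lemma \ref{shadow} applies to its periodic continuation.

The $2^n$ words of length $n$ give $2^n$ solutions that start in the box at $\alpha$ and traverse different paths in time $O(n|\log\eps|)$. Take two solutions that start in this box and stay within distance $\delta$ on the torus during this time. They are equally close in $\R^3$, so for small $\delta$ they follow the same path. Hence our $2^n$ solutions are $\delta$-separated, which proves (i).

Next, $U_1$, $U_2$ and $U_1U_2=R_1(R_0R_2R_0)$ are each a product of half-turns about two nonparallel lines from \eqref{axes}. They are therefore screw motions with angle $\pi$, along the three different coordinate directions. Their squares are nonzero translations in $(2\pi\Z)^3$ along these directions. It follows that $U_1U_2^2U_1^{-1}=U_2^{-2}$ and $U_2U_1^2U_2^{-1}=U_1^{-2}$, and so
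$$
(U_1U_2^2U_1)(U_2U_1^2U_2)=(U_2^{-2}U_1^2)(U_1^{-2}U_2^2)=\mathrm{id}.
$$
Thus $U_1^{-1}$ and $U_2^{-1}$ are also words in $U_1,U_2$, and the nonempty words form a group. This group contains all translations in $(2\pi N\Z)^3$ for some $N$, which we may take to be the same for the six arcs. Lemma \ref{shadow}, applied to a word equal to the translation by $2\pi Nk$, now gives (iii).

Finally, fix one such word for each of the seven vectors $k\in\Z^3$ with $|k|\le1$. If the steps $k_{n+1}-k_n$ form a periodic sequence, concatenate the corresponding words. Lemma \ref{shadow} then gives (ii), after a translation, with $M$ independent of the sequence. In general, approximate the steps by periodic sequences that agree with them for $|n|\le j$. Normalize $t_0=0$ and pass to a subsequential limit as $j\to\infty$. \qed

\section{Proof of Theorem \ref{layer}}
After a cyclic permutation and a change of the time unit, $A$ is the smallest parameter and $B+C=2$. So the flow is \eqref{pqc} with small $a>0$. The condition $|B^2-C^2|\le A^2$ says that $2b=a^2\Delta$ with $|\Delta|\le1$. The substitution $(p,c)\mapsto(-p,-c)$ changes the sign of $b$, so we may assume that $\Delta\le0$.

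When $a=0$, the point $(p,q)$ moves along the level sets of $H=2\sin p\cos q$, and $\nabla H$ is twice its velocity turned clockwise by $\frac\pi2$. The set $\{H=0\}$ is a square grid with sides of length $\pi$. Its corners $(p_0,q_0)\in\pi\Z\times(\frac\pi2+\pi\Z)$ are saddles, of {\it type} $\kappa=\cos p_0\sin q_0=\pm1$. The outgoing sides are horizontal at corners of type $1$ and vertical at corners of type $-1$.

Our orbits alternate between long stays at corners, during which the {\it phase} $c$ drifts, and short excursions along the grid. Again $\delta$ is small and fixed, and $o(1)$ refers to the limit $a\to0$.

\medskip

\nit{\bf Step 1:} Near a corner let $\tilde p=p-p_0$, $\tilde q=q-q_0$ and $\rho=|\tilde p|+|\tilde q|$. Put
$$
(\xi,\eta)=(\tilde p+\kappa a\sin c,\ \tilde q+\kappa a\cos c)
$$
if $\kappa=1$, and swap the two entries if $\kappa=-1$. In the box $|\xi|,|\eta|\le\delta$, the system \eqref{pqc} gives
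\begin{equation}\label{corner}
\begin{gathered}
\dot\xi=\xi+O(\delta^2|\xi|+a\rho^2+a^3),\qquad\dot\eta=-\eta+O(\delta^2|\eta|+a\rho^2+a^3),\\
\dot c=-2\kappa\sin\tilde p\sin\tilde q+\kappa a^2\Delta\cos\tilde p\cos\tilde q .
\end{gathered}
\end{equation}
So solutions enter the box through $|\eta|=\delta$ and leave it through $|\xi|=\delta$, transversally in both cases.

\begin{lem}\label{drift}
Fix $K>0$. Let a solution enter the box at time $0$ with $H=O(a)$, and leave it at time $T\in[a^{-1},Ka^{-2}]$. Then $H=O(\delta a)$ at time $T$, and $c(T)=\bar c(a^2T)+o(1)$, where
$$
\bar c\,'=\kappa(\Delta-\sin2\bar c),\qquad\bar c(0)=c(0).
$$
\end{lem}

{\it Proof.} Integrate the equation for $\eta$ forward from $0$ and the one for $\xi$ backward from $T$. This gives
\begin{equation}\label{crude}
\eta=O(\delta e^{-t/2}+a),\qquad\xi=O(\delta e^{(t-T)/2}+a),
\end{equation}
which proves the claim about $H$. It also shows that $\rho^2=O(E^2+a^2)$, where $E=e^{-t/2}+e^{(t-T)/2}$. Inserting this into \eqref{corner} and integrating again, we obtain
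$$
\eta=O(e^{-t/2}+aE+a^3),\qquad\xi=O(e^{(t-T)/2}+aE+a^3).
$$
Since $\tilde p\tilde q=a^2\sin c\cos c+O(|\xi\eta|+a|\xi|+a|\eta|)$, it follows that
$$
\dot c=\kappa a^2(\Delta-\sin2c)+O(e^{-T/2}+aE+a^4).
$$
The integral of the error over $[0,T]$ is $o(1)$, so Gronwall's inequality finishes the proof. \qed

\nit{\bf Step 2:} We now follow a solution that leaves a box with $H=O(\delta a)$. We have
$$
\dot H=a(\sin c,-\cos c)\cdot\nabla H+O(a^2),\qquad\dot c=H+O(a^2),
$$
and $\int|\nabla H|\,dt=2\pi$ along a side of the grid when $a=0$. Hence a passage along a side with direction $\rightarrow$, $\downarrow$, $\leftarrow$, $\uparrow$ changes $H/(2\pi a)$ by
$$
\cos c,\qquad-\sin c,\qquad-\cos c,\qquad\sin c,
$$
respectively, up to an error $O(\delta)$.

Suppose that the solution enters the next box with $H=O(a)$ and $|H|\ge\theta a$, where $\theta\gg\delta$. Then $|\xi|\ge\theta a/(3\delta)$ at that moment, so $|\xi|$ grows exponentially by \eqref{corner}. The solution leaves the box in time $O(|\log a|)$, turning right if $H>0$ and left if $H<0$. By \eqref{crude}, $H$ changes by only $O(\delta a)$ inside the box. Throughout such passages, $c$ changes by $o(1)$.

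Let $c_1=\arctan\frac12$, $c_2=\frac\pi4$ and $c_3=\arctan2$, and abbreviate $\mathsf s=\sin c$ and $\mathsf c=\cos c$. The rules above give the following three excursions, for initial phases close to $c_j$.
$$
\begin{array}{c|c|l|l|c}
j&\text{initial type}&\text{sides}&\text{successive values of }H/(2\pi a)&\text{final type}\\\hline
1&1&\rightarrow\ \downarrow\ \leftarrow\ \downarrow\ \rightarrow&\mathsf c,\ \ \mathsf c-\mathsf s,\ \ -\mathsf s,\ \ -2\mathsf s,\ \ \mathsf c-2\mathsf s&-1\\
2&1&\rightarrow\ \downarrow&\mathsf c,\ \ \mathsf c-\mathsf s&1\\
3&-1&\downarrow\ \rightarrow\ \uparrow\ \rightarrow\ \downarrow&-\mathsf s,\ \ \mathsf c-\mathsf s,\ \ \mathsf c,\ \ 2\mathsf c,\ \ 2\mathsf c-\mathsf s&1
\end{array}
$$
In row $j$, the last value changes sign at $c_j$, and the earlier ones do not vanish there.

\medskip

\nit{\bf Step 3:} Fix a small $\gamma>0$, put $I_j=[c_j-\gamma,c_j+\gamma]$, and take $\delta\ll\gamma$. A {\it $j$-arc} is a continuous curve on the exit face of a box, where the type of the corner and the outgoing side are as in row $j$. We require that $H=O(\delta a)$ on it, with the constant from Lemma \ref{drift}, and that its phases lie in $I_j$ and run from one end of $I_j$ to the other. Such arcs exist: take $\eta=0$ and vary $c$.

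\begin{lem}\label{arcs}
Let $(j,k)$ be one of $(3,1)$, $(3,2)$, $(2,1)$, $(1,3)$. Then each $j$-arc has a subarc that makes excursion $j$, stays at the final corner, and is carried onto a $k$-arc in time $O(a^{-2})$.
\end{lem}

{\it Proof.} By Step 2, the arc reaches the final box with $H=O(a)$ and with phases within $2\gamma$ of $c_j$. At its two ends, $H/a$ has opposite signs and modulus at least a fixed multiple of $\gamma$. So the ends leave the box through opposite faces in time $O(|\log a|)$.

Start from the end that leaves through the face required in row $k$. The set of points of the arc that leave through this face is open, and the exit time $T$ is continuous on it. This set is not the whole arc. So $T$ tends to infinity along its first component, and for any $K$ there is a subarc on which $T$ runs through $[a^{-1},Ka^{-2}]$.

Since $\Delta\le0$, on $(0,\frac\pi2)$ the function $\bar c$ decreases when $\kappa=1$ and increases when $\kappa=-1$, with speed at least $\sin2\bar c$. For each of the four pairs it therefore moves from $c_j$ toward $c_k$. It passes $I_k$ within a time $K$ that is independent of $a$ and $\Delta$. By Lemma \ref{drift}, the exit phases along our subarc run across $I_k$, and a further subarc is carried onto a $k$-arc. \qed

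By Lemma \ref{arcs}, each concatenation of $n$ blocks of excursions $(3,1)$ and $(3,2,1)$ is performed by a solution in time $O(na^{-2})$. All these solutions can be started on the same $3$-arc. After excursion $3$, the two blocks continue with $\rightarrow\,\downarrow\,\leftarrow$ and $\rightarrow\,\downarrow\,\rightarrow$, respectively. So different concatenations give different paths in the grid, and the $2^n$ solutions are $\delta$-separated on the torus. The topological entropy is therefore at least a positive multiple of $a^2$. \qed

\end{document}
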